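\documentclass[11pt]{amsart}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand\Q{\mathbb Q}
\newcommand\Z{\mathbb Z}
\newcommand\rH{\overline H}
\newcommand\fsl{\mathfrak{sl}}
\DeclareMathOperator{\ad}{ad}

\title{A Remark on Rasmussen's Canceling Differentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that Rasmussen's differentials $d_1$ and $d_{-1}$ on the reduced
HOMFLY-PT homology of a knot belong to an action of the Lie superalgebra
$\fsl(2|1)$. As a consequence they anticommute, are exchanged by an involution,
and are exact away from one line of gradings. For positive braid knots this
proves the case $N=\pm1$ of the conjecture of Dunfield, Gukov and Rasmussen.
\end{abstract}

\maketitle

\section{Introduction}

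Dunfield, Gukov and Rasmussen \cite{dgr} conjectured that the reduced HOMFLY-PT
homology $\rH(K)$ of a knot carries a family of differentials $d_N$. The two
``canceling'' differentials $d_1$ and $d_{-1}$ should
\begin{enumerate}
\item[(a)] anticommute,
\item[(b)] be exchanged by an involution of $\rH(K)$, and
\item[(c)] have one-dimensional homology.
\end{enumerate}
The problem has been approached from two sides. Rasmussen \cite{rasmussen}
constructed two spectral sequences from $\rH(K)$ to $\Q$ whose first
differentials have the predicted degrees. His constructions look unrelated, and
(c) amounts to the vanishing of all later differentials. Gorsky, Hogancamp and
Mellit \cite{ghm} proved the predicted symmetry of the groups by means of an
$\fsl(2)$-action. Chandler and Gorsky \cite{cg} used this action to define a
partner of $d_1$, a priori different from Rasmussen's $d_{-1}$, and examined the
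knots with at most $11$ crossings. Property (c) holds for thin knots for grading
reasons. It also holds in the conjectural Cherednik algebra model for torus
knots \cite{gors}, and Gorsky and Mellit \cite{gm} have computed differentials
for the knots $T_{n,n+1}$.

In this note we extend the $\fsl(2)$-action to an action of $\fsl(2|1)$ that
contains both of Rasmussen's differentials. This proves (a) and (b) for every
knot, and shows that the homology of each differential lies on a single line in
the $(q,a)$-plane. We deduce (c) for all closures of braids with at most two
negative or at most two positive crossings, a class that includes all torus
knots and all algebraic knots. We do not prove (c) on that line for arbitrary
knots.

The method comes from Jaeger's treatment of totally twisted Khovanov homology
\cite{jaeger}, where a weighted marking is moved past a crossing by an
isomorphism of the form $1+w\eta$, with $\eta$ running against the differential.
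We regard the horizontal differential of the HOMFLY-PT complex as a sum of
weighted markings and remove all of them in this way. What is left is a Koszul
complex, on which the Poincar\'e lemma provides a homotopy. Because the weights
are linear functions, carrying this homotopy back costs only one step of the
filtration. The maps $\xi_c$ below are the usual dot-sliding homotopies
\cite{bs,gh}, and the maps $\eta_c$ are analogues of the Hochschild dots of
\cite{hm}.

\section{Definitions}

We follow Rasmussen's description \cite{rasmussen} of the complex of Khovanov
and Rozansky \cite{kr}, written in convenient coordinates. Coefficients are
rational, and all brackets are graded commutators.

Let $D$ be a closed braid diagram of a knot $K$, with $b$ strands and writhe $w$.
Give each edge a variable. At a crossing $c$, call the incoming variables
$x_1,x_2$ and the outgoing ones $y_1,y_2$, both from left to right. The reduced
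edge ring $R$ is the polynomial ring on the edges, modulo the relations
$x_1+x_2=y_1+y_2$ and modulo the variable of one marked edge. Put
\[
u_c=y_1-x_2,\qquad v_c=y_1-x_1 .
\]
Travel along $K$, starting at the marked edge. We pass through each crossing
twice, and at a passage $p$ through the crossing $c(p)$ the edge variable changes
by $\epsilon_pu_{c(p)}$. Here $\epsilon_p=1$ for the passage from $x_2$ to $y_1$,
and $\epsilon_p=-1$ for the other one. Hence $R$ is the polynomial ring on the
$u_c$, and
\begin{equation}\label{matrix}
v_c=\sum_{c'\ne c}A_{cc'}u_{c'},\qquad
A_{cc'}=\sum_{\substack{c(p)=c,\ c(p')=c'\\ p'<p}}\epsilon_p\epsilon_{p'} .
\end{equation}
We set $A_{cc}=0$. The matrix $A$ is antisymmetric, since the two signs at any
crossing add up to zero. The entry $A_{cc'}$ is $\pm1$ if the passages through
$c$ and $c'$ alternate, and $0$ otherwise.

Let $C_c$ be the free $\Q[u_c]$-module on $I_0,I_1,B_0,B_1$. It has three
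gradings $(i,j,k)$, of which the first two are the $q$- and $a$-gradings. The
variable $u=u_c$ has degree $(2,0,0)$, and the generators have the following
degrees.
\[
\begin{array}{c|cccc}
 & I_0 & I_1 & B_0 & B_1\\ \hline
c\text{ positive} & (0,0,0) & (0,-2,0) & (0,0,-2) & (2,-2,-2)\\
c\text{ negative} & (0,0,0) & (0,-2,0) & (-2,0,2) & (0,-2,2)
\end{array}
\]
The parity of an element is that of $(j+k)/2$. Define four odd
$\Q[u]$-linear maps by
\begin{align*}
m&\colon\ I_1\mapsto I_0,\quad B_1\mapsto uB_0, &
n&\colon\ I_0\mapsto uI_1,\quad B_0\mapsto B_1,\\
\chi_+&\colon\ B_0\mapsto I_0,\quad B_1\mapsto -uI_1, &
\chi_-&\colon\ I_0\mapsto uB_0,\quad I_1\mapsto -B_1 .
\end{align*}
Here and below, generators that are not mentioned are sent to zero. All four maps
square to zero, and
\begin{equation}\label{local}
[m,n]=[\chi_+,\chi_-]=u,\qquad [m,\chi_\pm]=[n,\chi_\pm]=0 .
\end{equation}
We write $(\chi_c,\xi_c)=(\chi_+,\chi_-)$ at a positive crossing and
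$(\chi_c,\xi_c)=(\chi_-,\chi_+)$ at a negative one.

Let $C=\bigotimes_cC_c$, where the tensor product is taken over $\Q$ with the
usual sign rule, and shift its degrees by $(-w+b-1,\,w+b-1,\,w-b+1)$. This is a
free $R$-module with three anticommuting differentials
\[
d_+=\sum_cv_cm_c,\qquad d_v=\sum_c\chi_c,\qquad d_-=\sum_cn_c
\]
of degrees $(2,2,0)$, $(0,0,2)$ and $(2,-2,0)$. (The bracket
$[d_+,d_-]=\sum u_cv_c$ vanishes because $A$ is antisymmetric.) Up to the signs
of generators, this is Rasmussen's reduced complex for the potential $x^2/2$. The
reduced HOMFLY-PT homology is
\[
\rH(K)=H\bigl(H(C,d_+),d_v\bigr).
\]
It is finite-dimensional, and $i$ and $j$ take even values on it.

The differential $d_1$ is the map that $d_-$ induces on $\rH(K)$. To define
$d_{-1}$, filter $C$ by $k$ and consider the spectral sequence of $d=d_++d_v$.
Its $E_2$ page is $\rH(K)$, and $d_{-1}$ is the differential on this page. It has
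degree $(-2,-2,4)$. The differential on $E_r$ preserves $i-j$ and lowers $j$ by
$2(r-1)$. Finally, let $h$ and $z$ be the operators that multiply a homogeneous
element by $i/2$ and $j/2$.

\section{Properties of the differential $d_{-1}$}

The following result uses nothing beyond the definitions.

\begin{theorem}\label{homotopy}
There is an operator $\kappa$ of degree $(2,2,-4)$ on $\rH(K)$ such that
$\kappa^2=0$ and
\[
d_{-1}\kappa+\kappa d_{-1}=h-z .
\]
\end{theorem}

\begin{corollary}\label{line}
The homology of $d_{-1}$ is supported on the line $i=j$.
\end{corollary}
\begin{proof}
The operator $h-z$ is null-homotopic, and it is invertible where $i\ne j$.
\end{proof}

For example, the homology of the positive trefoil has generators in degrees
$(2,2,-2)$, $(0,4,-2)$ and $(-2,2,2)$. The first lies on the line, and $d_{-1}$
maps the second to the third.

To pass from $C$ to $\rH(K)$ we use a standard observation.

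\begin{lemma}\label{pass}
Let $s=s_1+s_2$ be an operator of fixed parity on $C$, where $s_r$ lowers $k$ by
$2r$. Suppose that $g=[d,s]$ preserves $k$. Then $g$ and $s_2$ induce operators
on $\rH(K)$, and these satisfy $[d_{-1},s_2]=g$.
\end{lemma}
\begin{proof}
Since $g$ commutes with $d$ and preserves $k$, it commutes with $d_+$ and $d_v$.
Sorting the equation $[d,s]=g$ by degree gives $[d_+,s_2]=0$ and
$[d_v,s_2]=-[d_+,s_1]$. So $s_2$ acts on $H(C,d_+)$, and there it commutes with
$d_v$.

A class in $\rH(K)$ is represented by an element $x=x_0+x_1$, with terms in
degrees $k$ and $k+2$, such that $y=dx$ has degree $k+4$. Then
$d_{-1}[x_0]=[y]$. The lowest term of $sx$ is $s_2x_0$. The element
\[
d(sx)=gx+(-1)^{|s|}sy
\]
has no terms of degree less than $k$, and its term of degree $k$ is
$gx_0+(-1)^{|s|}s_2y$. This term therefore represents $d_{-1}[s_2x_0]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{homotopy}]
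First, we remove the markings $v_cm_c$. Define an even map $\eta_c$ by
$I_1\mapsto B_0$ if $c$ is positive and by $B_1\mapsto I_0$ if $c$ is negative.
In both cases
\[
\chi_c\eta_c-\eta_c\chi_c=m_c,\qquad \eta_c^2=\eta_cm_c=0 .
\]
Hence $(1-v_c\eta_c)\,\chi_c\,(1+v_c\eta_c)=\chi_c+v_cm_c$. As $\eta_c$ is
$R$-linear and commutes with the maps at all other crossings, the automorphism
$\Phi=\prod_c(1-v_c\eta_c)$ satisfies
\begin{equation}\label{slide}
\Phi\,d_v\,\Phi^{-1}=d .
\end{equation}
Each $v_c\eta_c$ has degree $(2,2,-2)$, so $\Phi$ commutes with $h-z$.

Next, we find a homotopy for $h-z$ on $(C,d_v)$, which is a tensor product of
complexes in one variable each. Write $\partial_c=\partial/\partial u_c$. The
overall shift contributes $-w$ to $h-z$, and we distribute this among the
crossings. Then $h-z=\sum_c(u_c\partial_c+\omega_c)$, where $\omega_c$ multiplies
the generators $I_0,I_1,B_0,B_1$ by
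\begin{equation}\label{weights}
-1,\,0,\,-1,\,1\quad(c\text{ positive}),\qquad\qquad
1,\,2,\,0,\,2\quad(c\text{ negative}).
\end{equation}
Let $\lambda_c$ be the map $I_0\mapsto-B_0$ if $c$ is positive and
$B_1\mapsto-2I_1$ if $c$ is negative, and put $\pi_c=\xi_c\partial_c+\lambda_c$.
For a polynomial $P(u)$ this means
\begin{align*}
\pi_c(PI_1)&=-P'B_1, & \pi_c(PI_0)&=(uP'-P)B_0 && (c\text{ positive}),\\
\pi_c(PB_0)&=P'I_0, & \pi_c(PB_1)&=-(uP'+2P)I_1 && (c\text{ negative}).
\end{align*}
Evaluating on the four generators gives $[\chi_c,\pi_c]=u_c\partial_c+\omega_c$.
Thus $\pi=\sum_c\pi_c$ satisfies $[d_v,\pi]=h-z$, and by \eqref{slide},
\[
[d,\Phi\pi\Phi^{-1}]=h-z .
\]

Finally, we compute $\Phi\pi\Phi^{-1}$. Each of $\xi_c,\eta_c,\lambda_c$ lowers
$k$ by $2$, while $k$ takes only two values on $C_c$. So the product of any two
of them at the same crossing is zero. In particular these maps generate a graded
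commutative algebra, and $\Phi$ commutes with $\xi_c$ and $\lambda_c$. By
\eqref{matrix} we have
$\Phi\partial_c\Phi^{-1}=\partial_c+\sum_{c'}A_{c'c}\eta_{c'}$. Therefore
\begin{equation}\label{kappa}
\Phi\pi\Phi^{-1}=\pi+\tilde\kappa,\qquad
\tilde\kappa=\sum_{c,c'}A_{c'c}\,\xi_c\eta_{c'} .
\end{equation}
Here $\pi$ lowers $k$ by $2$, and $\tilde\kappa$ has degree $(2,2,-4)$. By
Lemma~\ref{pass}, $\tilde\kappa$ induces an operator $\kappa$ with
$[d_{-1},\kappa]=h-z$. Being an odd element of a graded commutative algebra,
$\tilde\kappa$ squares to zero.
\end{proof}

Equation \eqref{slide} also recovers Rasmussen's result that the spectral
sequence converges to $\Q$, since each $(C_c,\chi_c)$ has one-dimensional
homology.

\section{Relation to the symmetry of Gorsky, Hogancamp and Mellit}

In this section we construct the rest of the action. Consider the operator
\[
\tilde e=\tfrac12\sum_{c,c'}A_{cc'}\,\xi_c\xi_{c'}
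\]
of degree $(4,0,-4)$.

\begin{lemma}\label{e}
The operator $\tilde e$ induces an operator $e$ on $\rH(K)$, and
\[
[e,d_{-1}]=d_1,\qquad [e,d_1]=0,\qquad [e,\kappa]=0 .
\]
\end{lemma}
\begin{proof}
By \eqref{local} we have $[d,\xi_c]=u_c$. Since $A$ is antisymmetric,
\[
[d,\tilde e]=\tfrac12\sum_{c,c'}A_{cc'}(u_c\xi_{c'}-u_{c'}\xi_c)=-\sum_cv_c\xi_c .
\]
Define an even map $\mu_c$ by $I_0\mapsto B_1$ if $c$ is positive and by
$B_0\mapsto I_1$ if $c$ is negative. It lowers $k$ by $2$. In both cases
$[m_c,\mu_c]=\xi_c$ and $[\chi_c,\mu_c]=-n_c$, so $[d,\mu_c]=v_c\xi_c-n_c$. Hence
\[
\Bigl[d,\ \sum_c\mu_c+\tilde e\Bigr]=-d_- ,
\]
and Lemma~\ref{pass} gives $[d_{-1},e]=-d_1$. The other two relations already
hold on $C$. Indeed, each $\xi_c$ anticommutes with $d_-$ by \eqref{local}, and
$\tilde e$ and $\tilde\kappa$ lie in the same graded commutative algebra.
\end{proof}

Up to a nonzero constant, $e$ is the operator $F_2$ of \cite{ghm}. To compare the
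definitions, recall that $(H(C,d_+),d_v)$ is the reduced Hochschild homology of
the Rouquier complex \cite{khovanov}. Under this identification the $\xi_c$ are
the dot-sliding homotopies. The operator $F_2$ is built from a homotopy $u_2$
that vanishes on a single crossing and satisfies
\[
\Delta(u_2)=u_2\otimes1+1\otimes u_2+\sum_a\xi_a\otimes\xi_a
\]
under composition of braids, where $\xi_a$ slides a dot along the whole of the
$a$th strand. When the strands are joined into one component, the products of the
homotopies of distinct strands are added in the same way. On the reduced homology
of a knot, $F_2$ is thus given, up to sign, by
\[
\sum_{p'<p}\epsilon_p\epsilon_{p'}\,\xi_{c(p)}\xi_{c(p')},
\]
which equals $2\tilde e$ by \eqref{matrix}. (The same sum appears in Khovanov
homology in \cite{sano}, and the relation $[F_2,d_1]=0$ is in \cite{cg}.) In our
gradings, the hard Lefschetz theorem of \cite{ghm} reads as follows.

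\begin{theorem}[Gorsky, Hogancamp and Mellit]\label{lefschetz}
For every $r\ge0$, the map
$e^r\colon\rH^{-2r,j,k}(K)\to\rH^{2r,j,k-4r}(K)$ is an isomorphism.
\end{theorem}

Equivalently, there is a unique operator $f$, of degree $(-4,0,4)$, such that
$(e,h,f)$ is an $\fsl(2)$-triple. Put $\kappa'=[f,\kappa]$.

\begin{theorem}\label{action}
The even operators $e,f,h,z$ and the odd operators $d_1,d_{-1},\kappa,\kappa'$
define an action of $\fsl(2|1)$ on $\rH(K)$ that preserves $i+j+k$. Explicitly:
\begin{enumerate}
\item $z$ commutes with $\fsl(2)$, and the pairs $(d_1,d_{-1})$ and
$(\kappa,\kappa')$ transform as standard representations of $\fsl(2)$, of
$z$-weights $-1$ and $1$;
\item the two operators in each pair anticommute and square to zero;
\item the remaining brackets are
\begin{align*}
[d_{-1},\kappa]&=h-z, & [d_1,\kappa]&=-2e,\\
[d_{-1},\kappa']&=2f, & [d_1,\kappa']&=h+z .
\end{align*}
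\end{enumerate}
\end{theorem}

\begin{corollary}\label{symmetry}
For every knot, $d_1d_{-1}+d_{-1}d_1=0$. There is an involution $\varphi$ of
$\rH(K)$ that takes degree $(i,j,k)$ to $(-i,j,k+2i)$ and satisfies
$\varphi d_{-1}=d_1\varphi$. The homology of $d_1$ is supported on the line
$i=-j$.
\end{corollary}
\begin{proof}
The first and last claims follow from (2) and from $[d_1,\kappa']=h+z$. For the
involution, note that all eight operators preserve the parity of $h+z$. Let
$\zeta$ equal $z$ where this parity is even and $z+1$ where it is odd. The action
of $\fsl(2)$ then integrates to one of $GL_2$, in which $\mathrm{diag}(s,t)$ acts
as $s^{(\zeta+h)/2}t^{(\zeta-h)/2}$. The nontrivial permutation matrix acts as an
involution with the stated effect on degrees. By (1), it conjugates $d_{-1}$ to
$\pm d_1$. If the sign is negative, we multiply the involution by $(-1)^z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{action}]
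The claims about $z$ and $i+j+k$ can be read off from the degrees. Regard
$\operatorname{End}\rH(K)$ as a finite-dimensional $\fsl(2)$-module. The vector
$d_{-1}$ has weight $-1$, and it is killed by $(\ad e)^2$ by Lemma~\ref{e}. A
nonzero vector of weight $-1$ in a simple module of dimension greater than $2$ is
not killed by $e^2$. So $d_{-1}$ lies in a sum of standard representations, which
gives $[f,d_{-1}]=0$ and $[f,d_1]=d_{-1}$. The vector $\kappa$ has weight $1$ and
is killed by $\ad e$, so $[e,\kappa']=\kappa$ and $[f,\kappa']=0$. This proves
(1).

For (2), apply $\ad e$ twice to $d_{-1}^2=0$, and $\ad f$ twice to $\kappa^2=0$.

The first identity in (3) is Theorem~\ref{homotopy}. Applying $\ad e$ to it gives
$[d_1,\kappa]=-2e$, and applying $\ad f$ gives $[d_{-1},\kappa']=2f$. Applying
$\ad f$ to $[d_1,\kappa]=-2e$ gives $[d_{-1},\kappa]+[d_1,\kappa']=2h$, which
yields the last identity.
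\end{proof}

The action is constructed from a braid diagram. We make no claim about the
dependence of $\kappa$ on that diagram.

\section{Positive Braids}

It remains to control the line $i=j$. Write $\rH_0(K)$ for the part of $\rH(K)$
that lies on it. We use the fact that passing to the mirror image dualizes
$\rH(K)$ and negates all three gradings \cite{ghmn}.

\begin{theorem}\label{braids}
Let $K$ be the closure of a braid with at most $r$ positive crossings, or with at
most $r$ negative crossings. Then $\rH_0(K)$ is supported in at most $\max(r,1)$
consecutive even values of $j$. If $K$ is a positive braid knot of genus $g$,
then $\rH_0(K)$ is one-dimensional, of degree $(2g,2g,-2g)$.
\end{theorem}

\begin{corollary}\label{cancel}
If $r\le2$, then $d_1$ and $d_{-1}$ have one-dimensional homology. Thus
\textup{(a)}, \textup{(b)} and \textup{(c)} all hold for $K$, and both of
Rasmussen's spectral sequences degenerate after their first differential.
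\end{corollary}
\begin{proof}
By Corollary~\ref{line}, the $E_3$ page of the spectral sequence of $d$ is a
subquotient of $\rH_0(K)$. Its $j$-gradings therefore differ by at most $2$. The
remaining differentials lower $j$ by at least $4$, so $E_3=E_\infty=\Q$.
Corollary~\ref{symmetry} gives the statement for $d_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{braids}]
By duality we may assume that $D$ has exactly $r$ positive crossings. Consider a
monomial in the $u_c$ times a tensor product of generators. Let $a_+$ and $a_-$
be the numbers of positive and negative crossings at which the generator has
subscript $1$. Up to the overall shift, the $j$-grading of this element is
$-2(a_++a_-)$. By \eqref{weights}, the eigenvalue of $h-z$ on it is at least
$-(r-a_+)+2a_-$. On the line $i=j$ we therefore have
\[
a_++2a_-\le r .
\]
So $0\le a_++a_-\le r$. The value $r$ is attained only by the constant multiples
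of one element $\gamma$, namely the product of $I_1$ at all positive crossings
and $B_0$ at all negative ones.

If $r=0$, then $\gamma$ spans the whole line. Its degree is $(-2g,-2g,2g)$, where
$2g=-w-b+1$. Dualizing proves the claim about positive braids.

If $r>0$, then $d_+\gamma$ is a combination of distinct generators whose
coefficients are $\pm v_c$, one for each positive crossing $c$. If one of these
is nonzero, $\gamma$ does not contribute to homology, and at most $r$ values of
$j$ remain. Otherwise, \eqref{matrix} shows that no crossing alternates with a
positive one. The positive crossings are then nugatory, and changing them gives a
diagram of $K$ with $r=0$.
\end{proof}

For positive braids the action determines more than the homology of the two
differentials. Let
$\mathcal P(K)=\sum q^ia^jt^k\dim\rH^{i,j,k}(K)$.

\begin{corollary}
If $K$ is a positive braid knot of genus $g$, then
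\[
\mathcal P(K)=\mathcal P(T_{2,2g+1})+(1+q^2a^{-2})(1+q^{-2}a^{-2}t^4)\,Q
\]
for a Laurent polynomial $Q$ with nonnegative coefficients.
\end{corollary}
\begin{proof}
We use the classification of finite-dimensional simple $\fsl(2|1)$-modules
\cite{snr}. Such a module is either typical, in which case it is free over the
exterior algebra on $d_1$ and $d_{-1}$, or it is one of the atypical modules
$L_\ell$ with $\ell\in\Z$. The module $L_\ell$ has dimension $2|\ell|+1$ and
contains a nonzero vector on which $h=z=\ell$.

Choose a composition series of $\rH(K)$ that is compatible with the grading
$i+j+k$. Since $d_{-1}$ is not acyclic, some factor is atypical. By
Theorem~\ref{braids} there is exactly one such factor, and it is $L_g$, placed in
$i+j+k=2g$. The same applies to $T_{2,2g+1}$, whose homology has dimension $2g+1$
and so equals this factor. The typical factors contribute the second term.
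\end{proof}

For a general knot, Corollary~\ref{line} and Corollary~\ref{symmetry} reduce (c)
to the question of whether $d_{-1}$ has one-dimensional homology on $\rH_0(K)$.
The homotopy \eqref{kappa} gives no information there, and we leave this question
open.

\end{document}
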